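\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Mov}{Mov}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\Ric}{Ric}

\begin{document}

\title[Open curves, quantum periods, and Galkin's bound]{Open curves, quantum periods,\\ and Galkin's lower bound\\ for K-semistable Fano manifolds}
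\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a Fano manifold $X$ of dimension $n$, let $\rho(X)$ be the spectral radius of quantum multiplication by $c_1(X)$. We lift the rational curves through a general point of $X$ to open curves in the anticanonical cone, and prove an open/closed equality which identifies the coefficients of the quantum period with volumes of spaces of such curves.

We also show that every rational ray in the interior of the cone of movable curves contains the class of a free rational curve. These two results are used to
\begin{itemize}
\item[(1)] prove Galkin's lower bound conjecture, that $\rho(X)\geq n+1$ with equality only for $\PP^n$, for all K-semistable Fano manifolds and in particular for all flag varieties, and
\item[(2)] prove that $\rho(X)\geq (n+1)^{R(X)}$ for every Fano manifold, where $R(X)$ is the greatest Ricci lower bound.
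\end{itemize}
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Galkin's lower bound conjecture}
Let $X$ be a complex Fano manifold of dimension $n$, and let $\star$ be its small quantum product with all Novikov variables set to $1$. Under mirror symmetry, the eigenvalues of $c_1(X)\star$ correspond to the critical values of a Landau--Ginzburg potential. Their largest modulus $\rho(X)$ plays a central role in the Gamma conjectures \cite{GGI}. For projective space it equals $n+1$, and Galkin \cite{Gal} conjectured that
\begin{equation}\label{eqn:galkin}
\rho(X)\geq n+1,\quad\text{with equality if and only if } X\cong\PP^n .
\end{equation}

This has been verified for Grassmannians by Evans--Schneider--Shifler--Short--Warman \cite{ESSSW}, for Lagrangian and orthogonal Grassmannians by Cheong--Han \cite{CH}, for del Pezzo surfaces by Hu--Ke--Li--Yang \cite{HKLY}, and for projective complete intersections by Ke \cite{Ke}. These proofs rest on explicit knowledge of the quantum cohomology. On the other hand, Hu--Ke--Li--Su \cite{HKLS} found counterexamples of the form $\PP_{\PP^m}(\cO\oplus\cO(3))$, so some hypothesis is needed. As far as we know, no general sufficient condition had been found, and \eqref{eqn:galkin} was open even for arbitrary flag varieties.

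We show that K-semistability is such a condition.

\begin{thm}[See Section \ref{sec:equality}]\label{thm:main}
Let $X$ be a K-semistable Fano manifold of dimension $n$, for instance a K\"ahler--Einstein one. Then $\rho(X)\geq n+1$, and equality holds if and only if $X\cong\PP^n$.
\end{thm}

This can be compared with Fujita's theorem \cite{Fuj} that $\PP^n$ is the unique K\"ahler--Einstein Fano manifold of largest anticanonical volume. A weaker inequality holds without any stability assumption. Let $R(X)\in(0,1]$ be the supremum of all $t\leq 1$ such that $\Ric(\omega)\geq t\omega$ for some K\"ahler form $\omega\in 2\pi c_1(X)$. It is known that $R(X)=1$ if and only if $X$ is K-semistable \cite{Li17}, and that $R(X)=\min\{1,\delta(X)\}$, where $\delta$ is the stability threshold \cite{BBJ,CRZ}.

\begin{thm}[See Section \ref{sec:inequality}]\label{thm:ricci}
Every Fano manifold of dimension $n$ satisfies $\rho(X)\geq (n+1)^{R(X)}$.
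\end{thm}

\subsection{Open curves}
Our approach has features in common with the work of Chan--Cho--Lau--Tseng \cite{CCLT} on toric Calabi--Yau orbifolds. They cap off a holomorphic disk at a new divisor at infinity, which produces a sphere through a generic point. The generic point singles out an unobstructed component of the curve, and the resulting closed invariant appears in the $H^0$-component of a $J$-function. Noncompactness is handled equivariantly. In their setting the closed side is known, and it computes the open side.

We work in the opposite direction, in an algebraic setting which does not depend on their results. For a Fano manifold, the $H^0$-component of the $J$-function is the quantum period $1+\sum G_Nt^N$, and its growth bounds $\rho(X)$ from below. Let $Y$ be the punctured anticanonical cone over $X$. It is a finite quotient of the complement of the zero section in the Calabi--Yau manifold $K_X$. After one point is removed, a rational curve in $X$ lifts to a polynomial map $\C\to Y$, which we call an \emph{open curve}. Capping it off at infinity and projecting to $X$ gives back the closed curve. The open curves which start at a fixed point form affine cones, and we have the following \emph{open/closed equality}.

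\begin{thm}[See Theorem \ref{thm:open_closed} and Proposition \ref{prop:jets}]\label{thm:oc_intro}
The coefficient $G_N$ is the sum of the volumes of the components of the space of open curves of degree $N$ through a very general point. If $f$ is a rational curve of degree $N$ through that point, and the canonical extension $0\to\cO_X\to\cE\to T_X\to0$ splits on it as $f^*\cE=\bigoplus_{i=0}^n\cO(a_i)$, then
$$G_N\geq \frac{1}{a_0!\,a_1!\cdots a_n!}.$$
\end{thm}

The expression of the $J$-function as an equivariant integral over based maps is due to Givental \cite{Giv} and Braverman \cite{Bra}. Interpretations of $G_N$ as a count of curves or disks were given by Mandel \cite{Man}, Johnston \cite{Joh} and Tonkonog \cite{Ton}, in the presence of a suitable anticanonical divisor or of a monotone Lagrangian torus. We need neither.

The number $n+1$ in \eqref{eqn:galkin} now appears as the dimension of $Y$: if the $a_i$ are nearly equal, then $N!/\prod a_i!$ grows like $(n+1)^N$. For the case of equality we improve the estimate by an exponential factor, using the second fundamental form of the space of open curves.

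\subsection{Free rational curves}
To apply Theorem \ref{thm:oc_intro} we need rational curves on which $\cE$ is nearly balanced. By a computation of Tian \cite{Tia} (see also \cite{Li21}), K-semistability makes $\cE$ slope semistable with respect to the curve class $c_1(X)^{n-1}$. When the Picard number is larger than one, it is not clear that this class has anything to do with rational curves. The next theorem provides the link.

\begin{thm}[See Section \ref{sec:density}]\label{thm:free}
Let $X$ be a Fano manifold. Every rational class in the interior of the cone of movable curves has a positive multiple which is the class of a free rational curve.
\end{thm}

For Fano threefolds, the movable cone is generated by free rational curves \cite{BLRT}. We do not know of an earlier result of this kind in arbitrary dimension, and we make no claim about the boundary of the cone. The proof starts with curves of higher genus, obtained by Mori's use of Frobenius \cite{Mor}; compare the construction of free curves of higher genus by Jovanovic--Lehmann--Riedl \cite{JLR}. It then rescales these curves at a point, so that they degenerate to open curves. To pass from slopes to splitting types we use the Grauert--M\"ulich argument for free curves, following Patel--Riedl--Tseng \cite{PRT} and Lehmann--Riedl \cite{LR}.

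\subsection{Applications}
Flag varieties are K\"ahler--Einstein, so Theorem \ref{thm:main} gives:

\begin{corollary}
Galkin's conjecture \eqref{eqn:galkin} holds for every flag variety $G/P$.
\end{corollary}

Since $\rho$ is invariant under deformation, Theorem \ref{thm:ricci} also gives an obstruction to K\"ahler--Einstein metrics in terms of Gromov--Witten invariants.

\begin{corollary}
If $\rho(X)<n+1$, then every Fano manifold $X'$ deformation equivalent to $X$ is K-unstable, and $\delta(X')\leq\log\rho(X)/\log(n+1)$.
\end{corollary}

\subsection{Organization}
Section \ref{sec:prelim} collects what we need about rational curves, slopes, quantum periods and volumes. The open/closed equality is proved in Section \ref{sec:oc}. In Section \ref{sec:free} we construct free rational curves and bound their splitting types. Section \ref{sec:bounds} contains the proofs of Theorems \ref{thm:main} and \ref{thm:ricci}. Appendix \ref{app:tian} recalls Tian's curvature computation.

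\section{Preliminaries on Fano manifolds}\label{sec:prelim}

Throughout, $X$ is a Fano manifold of dimension $n\geq2$; the case $n=1$ is trivial. We write $c_1=c_1(X)$. The \emph{degree} of a curve is its intersection number with $c_1$.

\subsection{Rational curves}
A nonconstant map $f:\PP^1\to X$ is \emph{free} if $f^*T_X$ is nef. It then has degree at least $2$. We use the following facts from \cite[II.3, II.7, IV.3, V.2]{Kol96}.
\begin{enumerate}
\item Outside a countable union of proper closed subsets of $X$, every rational curve through a given point is free. We call such points \emph{very general}.
\item A general deformation of a free curve avoids any given closed subset of codimension two.
\item A tree of free curves can be smoothed to a free curve. In particular, the classes of free curves are closed under addition.
\item There is a rational curve on which $T_X$ is ample.
\end{enumerate}

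\subsection{The anticanonical cone}
Fix $\ell>0$ such that $L=\cO(-\ell K_X)$ is very ample, and put $V=H^0(X,L)^*$. Let $Y\subset V\setminus\{0\}$ be the punctured cone over $X\subset\PP(V)$. The $\C^*$-invariant vector fields on $Y$ form a subbundle $\cE\subset V\otimes L$ on $X$, whose pullback to $Y$ is $T_Y$. It fits into the \emph{canonical extension}
\begin{equation}\label{eqn:can}
0\longrightarrow\cO_X\longrightarrow\cE\longrightarrow T_X\longrightarrow0,
\end{equation}
whose class is a nonzero multiple of $c_1\in H^1(X,\Omega_X^1)$.

\subsection{Slopes}
Let $\Mov(X)\subset N_1(X)_{\mathbb R}$ be the closed cone of movable curves. It is dual to the cone of pseudo-effective divisors \cite{BDPP}. Fix a rational class $\alpha$ in its interior with $c_1\cdot\alpha=1$. The main example is
$$\alpha_0=c_1^{n-1}/c_1^n .$$
For a vector bundle $\cV$ on $X$, let $P_\cV$ be the least concave function on $[0,\rk\cV]$ such that $c_1(F)\cdot\alpha\leq P_\cV(\rk F)$ for every subsheaf $F\subset\cV$. This is the Harder--Narasimhan polygon. The \emph{slopes} of $\cV$ are the differences $P_\cV(i+1)-P_\cV(i)$, and $\cV$ is \emph{semistable} if they are all equal.

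\begin{thm}[Ou {\cite[Theorem 1.4]{Ou}}]\label{thm:ou}
If $Q$ is a torsion-free quotient of $T_X$, then $c_1(Q)$ is nonnegative on $\Mov(X)$.
\end{thm}

Hence the slopes $\mu_0\geq\dots\geq\mu_n$ of $\cE$ are nonnegative, and their sum is $1$. The next statement is proved in Appendix \ref{app:tian}.

\begin{prop}[after Tian \cite{Tia}]\label{prop:tian}
For $\alpha=\alpha_0$ we have $\mu_n\geq R(X)/(n+1)$. In particular, if $X$ is K-semistable, then $\cE$ is semistable with respect to $\alpha_0$.
\end{prop}

\subsection{The quantum period}
For $N\geq2$, put
$$G_N=\sum_{c_1\cdot\beta=N}\big\langle\psi^{N-2}[\pt]\big\rangle_{0,1,\beta},\qquad G(t)=1+\sum_{N\geq2}G_Nt^N .$$
All our bounds will be proved for the growth rate
$$\lambda(X)=\limsup_{N\to\infty}\big(N!\,|G_N|\big)^{1/N},$$
which is called the A-model conifold value in \cite{GHIKLS}. The following lemma is standard.

\begin{lemma}\label{lem:growth}
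We have $\lambda(X)\leq\rho(X)$.
\end{lemma}

\begin{proof}
Let $\{\phi_a\}$ and $\{\phi^a\}$ be dual bases of the even cohomology, and set
$$s(t)=[\pt]+\sum_{\beta\neq0}\sum_a t^{c_1\cdot\beta}\Big\langle\frac{[\pt]}{1-\psi},\phi_a\Big\rangle_{0,2,\beta}\phi^a .$$
The string equation gives $\int_Xs(t)=G(t)$. The series $s$ solves the quantum differential equation $t\,s'=c_1\star_ts$, where $\star_t$ weights the class $\beta$ by $t^{c_1\cdot\beta}$ \cite{Giv}. This equation has a regular singularity at $0$ and no other finite singularity, so $s$ is entire.

Let $\Delta$ act on $H^{2k}(X)$ as multiplication by $k$. Then $u=t^\Delta s$ satisfies $u'=(c_1\star+\Delta/t)u$. Given $\rho'>\rho(X)$, choose a norm in which $c_1\star$ has operator norm less than $\rho'$. Gr\"onwall's inequality along rays gives $|G(t)|\leq Ce^{\rho'|t|}$. Cauchy's estimate on the circle $|t|=N/\rho'$ then gives $\lambda(X)\leq\rho'$.
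\end{proof}

\subsection{Volumes of cones}
Let $\C^*$ act linearly on an affine space $\bA$ with positive weights, and let $Z\subset\bA$ be an invariant irreducible closed subvariety of dimension $N$. The ring $\cO(Z)$ is graded. We say that a function has \emph{weight at most $w$} if it lies in the sum $\cO(Z)_{\leq w}$ of the pieces of degree at most $w$. The \emph{volume} of $Z$ is
$$\vol(Z)=\lim_{w\to\infty}N!\,w^{-N}\dim\cO(Z)_{\leq w}>0 .$$
It is the equivariant multiplicity of $Z$ at the origin \cite[Section 4]{Bri}. That is, if $\hbar$ denotes the equivariant parameter, then
\begin{equation}\label{eqn:mult}
[Z]=\vol(Z)\,\hbar^{-N}[0]
\end{equation}
in the localized equivariant Chow group of $\bA$.

\begin{lemma}\label{lem:volume}
Let $g_1,\dots,g_N\in\cO(Z)$ have weights at most $w_1,\dots,w_N$. Suppose that a fiber of $g=(g_1,\dots,g_N)$ has an isolated point of multiplicity $D$ in the smooth locus of $Z$. Then $\vol(Z)\geq D/(w_1\cdots w_N)$.
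\end{lemma}

\begin{proof}
The map $g$ is dominant of degree at least $D$. Choose $b_1,\dots,b_D$ in $\cO(Z)$ which are linearly independent over $\C(g_1,\dots,g_N)$, and let $w_0$ bound their weights. The products $b_k\prod g_i^{m_i}$ with $\sum m_iw_i\leq w-w_0$ are linearly independent elements of $\cO(Z)_{\leq w}$. Their number is asymptotic to $Dw^N/(N!\prod w_i)$.
\end{proof}

\section{An open/closed equality}\label{sec:oc}

\subsection{Open curves}
Fix a very general point $p\in X$, a point $\tilde p\in Y$ above it, and a coordinate $z$ on $\PP^1$. A \emph{based map} is a map $f:\PP^1\to X$ with $f(0)=p$. For an integer $N\geq0$, let $\bA_N$ be the affine space of polynomials
$$\tilde p+v_1z+\dots+v_dz^d,\qquad v_k\in V,\quad d=\ell N .$$
The substitution $z\mapsto\epsilon z$ defines an action of $\C^*$ for which $v_k$ has weight $k$.

A based map $f$ of degree $N$ has a unique lift $\tilde f\in\bA_N$. This lift maps $\C$ into $Y$ and has $v_d\neq0$; it is the open curve of $f$. In this way the based maps of degree $N$ form an invariant locally closed subvariety $M_N\subset\bA_N$. Every nonconstant based map is free, so $M_N$ is smooth of pure dimension $N$. By \eqref{eqn:can}, its tangent space is
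\begin{equation}\label{eqn:tangent}
T_fM_N=H^0\big(f^*T_X(-[0])\big)=H^0\big(f^*\cE(-[0])\big)\subset V\otimes\C[z]_{\leq d}.
\end{equation}

Limits of open curves acquire zeros. For $0\leq N_0\leq N$, let $B(N,N_0)\subset\bA_N$ be the set of polynomials
\begin{equation}\label{eqn:broken}
\tilde f_0(z)\prod_i(1-t_iz)^{\ell N_i}
\end{equation}
such that:
\begin{itemize}
\item $f_0\in M_{N_0}$, and the $t_i\in\C$ are distinct;
\item for each $i$, a tree of rational curves of degree $N_i>0$ passes through $f_0(1/t_i)$;
\item $N_0+\sum_iN_i\leq N$.
\end{itemize}

\begin{lemma}\label{lem:broken}
The Zariski closure of $B(N,N_0)$ has dimension at most $(N+N_0)/2$.
\end{lemma}

\begin{proof}
The rational curves of degree $1$ sweep out a closed subset $\Lambda\subset X$. They are not free, so $p\notin\Lambda$, and $f_0^{-1}(\Lambda)$ is finite for every based map $f_0$. Thus, once $f_0$ is fixed, there are finitely many choices for each $t_i$ with $N_i=1$. At most $(N-N_0)/2$ of the indices have $N_i\geq2$, and $f_0$ depends on $N_0$ parameters.
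\end{proof}

\subsection{The equality}

\begin{thm}\label{thm:open_closed}
For $N\geq2$ we have
$$G_N=\sum_Z\vol(Z),$$
where $Z$ runs over the closures in $\bA_N$ of the components of $M_N$.
\end{thm}

\begin{proof}
Consider the union of the graph spaces $\overline{\mathcal M}_{0,0}(X\times\PP^1,(\beta,1))$ over all $\beta$ of degree $N$. A point of it consists of a map $f_0:\PP^1\to X$ with trees of rational curves attached. Let $\mathcal S$ be the locus where no tree is attached at $z=0$ and $f_0(0)=p$. Gysin pullback to $p$ gives a $\C^*$-equivariant virtual class $[\mathcal S]^{\mathrm{vir}}$ of dimension $N$.

Givental's morphism \cite{Giv}, \cite[Lemma 2.6]{LLY} maps the graph space to the projective space $\PP(V\otimes\C[z]_{\leq d})$. On $\mathcal S$ it is given by \eqref{eqn:broken}, and $\mathcal S$ is the preimage of $\bA_N$. We obtain a proper equivariant map $\Pi:\mathcal S\to\bA_N$.

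The image of $\Pi$ is contained in the union of $M_N$ and the sets $B(N,N_0)$ with $N_0<N$. The latter have dimension less than $N$ by Lemma \ref{lem:broken}. So the equivariant Chow group of the image in dimension $N$ is freely generated by the classes $[Z]$. Over $M_N$ the map $\Pi$ is an isomorphism and the deformation problem is unobstructed. Therefore
$$\Pi_*[\mathcal S]^{\mathrm{vir}}=\sum_Z[Z].$$

The fixed points of $\mathcal S$ are those with $f_0$ constant and a single tree, attached at $z=\infty$. They form the space of one-pointed stable maps of degree $N$ whose marked point goes to $p$. The virtual normal bundle has Euler class $\hbar(\hbar-\psi)$; the two factors come from moving the node and from smoothing it. Virtual localization \cite{GP} gives
$$\Pi_*[\mathcal S]^{\mathrm{vir}}=\sum_\beta\Big\langle\frac{[\pt]}{\hbar(\hbar-\psi)}\Big\rangle_{0,1,\beta}[0]=G_N\,\hbar^{-N}[0].$$
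Now compare with \eqref{eqn:mult}.
\end{proof}

\subsection{Taylor coefficients}
Let $f\in M_N$, and write $f^*\cE=\bigoplus_{i=0}^n\cO(a_i)$. Then $a_i\geq0$ and $\sum a_i=N$. Choose generators $\sigma_i(z)$ of the summands over $\C$ so that $T_fM_N$ consists of the sums
$$\xi=\sum_iu_i(z)\sigma_i(z),\qquad \deg u_i\leq a_i,\quad u_i(0)=0 .$$
Choose linear forms $y_0,\dots,y_n$ on $V$ with $y_i(\sigma_j(0))=\delta_{ij}$. The function $y_{i,k}=y_i(v_k)$ on $\bA_N$ is linear and has weight $k$.

\begin{prop}\label{prop:jets}
The functions $y_{i,k}$ with $0\leq i\leq n$ and $1\leq k\leq a_i$ restrict to a basis of $T_f^*M_N$. Consequently $G_N\geq1/\prod_ia_i!$.
\end{prop}

\begin{proof}
Let $\xi\neq0$ be a tangent vector, and let $k$ be its order of vanishing at $z=0$. Some $u_i$ has a nonzero coefficient of $z^k$. Then $k\leq a_i$, and $y_{i,k}(\xi)$ equals that coefficient. So the $N$ functions have no common zero on $T_fM_N\setminus\{0\}$, and they form a basis of the dual space. Apply Lemma \ref{lem:volume} with $D=1$ to the component containing $f$, and then Theorem \ref{thm:open_closed}.
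\end{proof}

\subsection{Examples}
\noindent(1) For $X=\PP^n$ we have $\cE=\cO(1)^{n+1}$ and $G_{(n+1)k}=1/(k!)^{n+1}$. The bound of Proposition \ref{prop:jets} is attained.

\noindent(2) For a quadric we have $G_{nk}=(2k)!/(k!)^{n+2}$, so $\lambda(X)=4^{1/n}n>n+1$. Since $N!/\prod a_i!\leq(n+1)^N$, Proposition \ref{prop:jets} cannot detect this strict inequality. That is the purpose of Section \ref{sec:second}.

\section{Free rational curves}\label{sec:free}

\subsection{Degeneration of curves of higher genus}

\begin{prop}\label{prop:degenerate}
Let $C$ be a smooth projective curve of genus $g$, and let $h:C\to X$ be a map such that $h^*T_X$ is ample. For infinitely many positive integers $q$ there is a free rational curve $f_q$ such that $q\,h_*[C]-[f_q]$ is effective and has degree at most $2(n+1)g$.
\end{prop}

\begin{proof}
Fix a point $c\in C$.

\emph{Step 1: curves of genus $g$ and large degree.}
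Spread out $X$, $C$, $c$, $h$ and generators of $\mathrm{Pic}(X)$ over a finitely generated subring of $\C$. Reduce modulo a maximal ideal at which the varieties stay smooth and $E=h^*T_X$ stays ample. Let $q$ be a power of the order of the residue field, and let $\Phi$ be the $q$-th power Frobenius of the reduction of $C$.

For large $q$ we have $H^1(\Phi^*E(-c))=0$. Indeed, otherwise Serre duality gives a line bundle quotient of $\Phi^*E$ of degree at most $2g-1$. By ampleness, every such quotient has degree at least $\eta q$, for some $\eta>0$ independent of $q$.

The relative scheme of morphisms is therefore smooth over the base at $h\circ\Phi$. By semicontinuity, there is a map $f:C\to X$ over $\C$ of class $\beta=q\,h_*[C]$ with $H^1(f^*T_X(-c))=0$. Evaluation at $c$ is smooth at $f$, so we may assume that $p=f(c)$ is very general.

Put $N=c_1\cdot\beta$, $d=\ell N$ and $\mathcal L=f^*L$. The maps of class $\beta$ which send $c$ to $p$ form a smooth space of dimension $N-ng$ near $f$. The Picard variety of $C$ has dimension $g$. So there is an irreducible family $M$ of such maps, all of which pull back $L$ to $\mathcal L$, with
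$$\dim M\geq N-(n+1)g .$$

\emph{Step 2: rescaling.}
Choose a local coordinate $z$ at $c$ and a local trivialization of $\mathcal L$. A member of $M$ is given by a unique $s\in V\otimes H^0(C,\mathcal L)$ with $s(0)=\tilde p$. Its Taylor polynomial of degree $d$ lies in $\bA_N$. This polynomial determines $s$, because a nonzero section of $\mathcal L$ vanishes to order at most $d$. We thus view $M$ as a constructible subset of $\bA_N$.

Take the closure of $\{(\epsilon,\epsilon\cdot x):\epsilon\in\C^*,\ x\in M\}$ in $\C\times\bA_N$, and let $W$ be its fiber over $\epsilon=0$. The weights are positive, so $W$ contains the constant polynomial $\tilde p$. In particular $W$ is nonempty, and hence $\dim W=\dim M$.

Let $w\in W$. There are $\epsilon_j\to0$ and $s_j\in M$ such that the Taylor polynomial of degree $d$ of $s_j(\epsilon_jz)$ tends to $w$. We claim that $s_j(\epsilon_jz)\to w(z)$ locally uniformly on $\C$.

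Choose a basis $\tau_k=z^k+O(z^{k+1})$ of $H^0(C,\mathcal L)$, where $k$ runs over a subset $K\subset\{0,\dots,d\}$, and write
$$s_j(\epsilon_jz)=\sum_{k\in K}b_{j,k}\,\epsilon_j^{-k}\tau_k(\epsilon_jz).$$
We have $\epsilon_j^{-k}\tau_k(\epsilon_jz)\to z^k$ locally uniformly. The $b_{j,k}$ are related to the Taylor coefficients with indices in $K$ by a matrix which tends to the identity. So they converge, and the claim follows.

\emph{Step 3: the limit curves.}
Let $\mathcal C$ be the blow-up of $C\times\C$ at $(c,0)$. Its central fiber is $C\cup\PP^1$, and $z/\epsilon$ is a coordinate on the exceptional curve. Regard $s_j$ as a map from the fiber over $\epsilon_j$ to $X$. After passing to a subsequence, the graphs converge to a stable map to $X\times(C\cup\PP^1)$. The limit has arithmetic genus $g$ and contains a copy of $C$. Its other components are therefore rational and form trees.

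By Step 2, the component lying over $\PP^1$ is the based map $f_0$ obtained by cancelling the common zeros of $w$. By the argument principle, a zero of $w$ of order $m$ carries a tree of $L$-degree $m$. Hence $w\in B(N,N_0)$, where $N_0$ is the degree of $f_0$. The remaining components show that $\beta-[f_0]$ is effective.

Choose $w\in W$ for which $N_0$ is largest. Lemma \ref{lem:broken} gives
$$N-(n+1)g\leq\dim W\leq(N+N_0)/2,$$
that is, $N-N_0\leq2(n+1)g$. For large $q$ the map $f_0$ is nonconstant. It is free because it passes through $p$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:free}}\label{sec:density}
Let $\mathcal F$ be the convex cone generated by the classes of free rational curves. Effective classes of bounded degree form a bounded set. By Proposition \ref{prop:degenerate}, the closure of $\mathcal F$ therefore contains the class of every curve on which $T_X$ is ample. We show that these classes generate a dense subcone of $\Mov(X)$.

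By \cite{BCHM}, $X$ is a Mori dream space in the sense of \cite{HK}. In particular, its pseudo-effective cone is generated by finitely many effective divisors. Let $X\dashrightarrow X'$ be a small $\mathbb Q$-factorial modification, and let $A$ be ample on $X'$. Let $C$ be a general complete intersection curve of members of $|m A|$, with $m\gg0$. It lies in the open set where $X$ and $X'$ agree, and it has positive intersection with every nonzero effective divisor.

Let $Q\neq0$ be a torsion-free quotient of $T_X$. By Theorem \ref{thm:ou}, $c_1(Q)$ is pseudo-effective. It is nonzero, because it is positive on a general rational curve on which $T_X$ is ample. So $c_1(Q)\cdot C>0$, and all slopes of $T_{X'}$ with respect to $A$ are positive. By the restriction theorem of Mehta--Ramanathan and Flenner \cite{Fle}, all slopes of $T_X|_C$ are positive. Thus $T_X|_C$ is ample \cite{Har}.

Now let $D$ be a $\mathbb Q$-divisor which is not pseudo-effective. A minimal model program for $D$ ends with a Mori fiber space $X''\to S$, on whose fibers $-D$ is ample. Let $A''$ be the sum of the pullback of an ample class on $S$ and a small ample class on $X''$. Then $D\cdot(A'')^{n-1}<0$ on $X''$. The contraction $X\dashrightarrow X''$ factors as a small modification $X\dashrightarrow X'$ followed by a morphism \cite{HK}. Pulling back $A''$ and perturbing it, we find an ample $A$ on $X'$ with $D\cdot A^{n-1}<0$.

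By duality, the closure of $\mathcal F$ is $\Mov(X)$. A convex cone contains the interior of its closure. So every rational interior class is a positive rational combination of classes of free curves. These classes are closed under addition, and the theorem follows. \qed

\subsection{Splitting types}
Let $\alpha$ be a rational class in the interior of $\Mov(X)$ with $c_1\cdot\alpha=1$. The next proposition is a form of the Grauert--M\"ulich theorem; cf. \cite{PRT,LR}. Its first step is a gluing argument in the style of Koll\'ar \cite{Kol00}.

\begin{prop}\label{prop:GM}
For infinitely many $N$ there is a component $\mathcal R_N$ of $\Mor(\PP^1,X)$, whose general member is free of class $N\alpha$, with the following property. Let $\cV$ be a vector bundle of rank $e$ on $X$, and let $f\in\mathcal R_N$ be general. Then every subsheaf of $f^*\cV$ of rank $i$ has degree at most $NP_\cV(i)+e^2$.
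\end{prop}

\begin{proof}
\emph{Step 1: irreducible fibers.}
By Theorem \ref{thm:free}, some component of the space of one-pointed free curves has class proportional to $\alpha$. Let $A_1,\dots,A_k$ be the components of its fiber over a general point $x\in X$. Fix $j\geq2$. Let $B_x$ be the set of stable maps obtained by attaching $j$ curves from each $A_i$ to a component which is contracted to $x$ and carries one marked point. Then $B_x$ is irreducible. It is preserved by monodromy in $x$, which only permutes the $A_i$.

The stack of one-pointed stable maps whose nonconstant components are all free is smooth over $X$. Let $\mathcal M$ be its connected component containing the sets $B_x$. Monodromy acts transitively on the components of the fiber $\mathcal M_x$, and it fixes the one containing $B_x$. Hence $\mathcal M_x$ is irreducible.

The general member of $\mathcal M$ has smooth domain. We obtain a component $\mathcal R_N$ for which the evaluation map $\mathrm{ev}:\mathcal R_N\times\PP^1\to X$ has irreducible general fiber. Different values of $j$ give different values of $N$.

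\emph{Step 2: descent.}
Restrict to the open set of free curves on which $f^*\cV=\bigoplus\cO(b_i)$ has the general splitting type $b_1\geq\dots\geq b_e$. Suppose that $b_i-b_{i+1}\geq2$. The first $i$ summands form a subbundle $\mathcal G\subset\mathrm{ev}^*\cV$. Its derivative along the fibers of $\mathrm{ev}$ is a map
$$\ker(d\,\mathrm{ev})\longrightarrow\mathcal Hom(\mathcal G,\mathrm{ev}^*\cV/\mathcal G).$$
On $\{f\}\times\PP^1$, the source is an extension of $T_{\PP^1}$ by the kernel of $H^0(f^*T_X)\otimes\cO\to f^*T_X$, and this kernel is $\cO(-1)^N$. All summands of the target have degree at most $-2$. So the derivative vanishes.

Since the general fiber of $\mathrm{ev}$ is irreducible, $\mathcal G$ comes from a saturated subsheaf $F\subset\cV$. A general $f$ avoids the locus where $F$ is not a subbundle. Therefore
$$b_1+\dots+b_i=c_1(F)\cdot N\alpha\leq NP_\cV(i).$$
This inequality also holds for $i=0$ and $i=e$. Between two consecutive indices at which it has been established, the $b_i$ differ by less than $e$. So the partial sums exceed their linear interpolation by at most $e^2$. We conclude by concavity of $P_\cV$.
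\end{proof}

\section{Lower bounds for the spectral radius}\label{sec:bounds}

\subsection{The inequality}\label{sec:inequality}
For a probability vector $x$, let $H(x)=-\sum x_i\log x_i$ be its entropy.

\begin{thm}\label{thm:entropy}
Let $\alpha$ be a rational class in the interior of $\Mov(X)$ with $c_1\cdot\alpha=1$, and let $\mu=(\mu_0,\dots,\mu_n)$ be the slopes of $\cE$. Then
$$\rho(X)\geq\lambda(X)\geq e^{H(\mu)} .$$
\end{thm}

\begin{proof}
Take a general $f\in\mathcal R_N$ such that $f(0)$ is very general, and write $f^*\cE=\bigoplus\cO(a_i)$ with $a_0\geq\dots\geq a_n$. By Proposition \ref{prop:jets},
$$N!\,G_N\geq\frac{N!}{a_0!\cdots a_n!}.$$
Pass to a sequence of $N$ along which $(a_i/N)$ tends to a probability vector $x$. Stirling's formula gives $\lambda(X)\geq e^{H(x)}$. By Proposition \ref{prop:GM}, each partial sum of $x$ is at most the corresponding partial sum of $\mu$. Entropy is Schur-concave, so $H(x)\geq H(\mu)$. The first inequality is Lemma \ref{lem:growth}.
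\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ricci}]
Take $\alpha=\alpha_0$. By Proposition \ref{prop:tian}, $\mu$ is a convex combination of the uniform vector, with weight $R(X)$, and another probability vector. Entropy is concave and nonnegative, so $H(\mu)\geq R(X)\log(n+1)$.
\end{proof}

\subsection{Second-order deformations}\label{sec:second}
Let $\II:S^2\cE\to(V\otimes L)/\cE$ be the second fundamental form of $Y\subset V$. Put
$$\cW=\{(\sigma,v)\in S^2\cE\oplus(V\otimes L):\ v\equiv\II(\sigma)\bmod\cE\}.$$
This is a subbundle, and there is an exact sequence
\begin{equation}\label{eqn:W}
0\longrightarrow\cE\longrightarrow\cW\longrightarrow S^2\cE\longrightarrow0 .
\end{equation}
Denote its class by $\theta\in H^1(X,\mathcal Hom(S^2\cE,\cE))$. We first show that, wherever $\theta$ is nondegenerate, each dimension improves Proposition \ref{prop:jets} by a constant factor.

\begin{prop}\label{prop:gain}
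Let $f\in M_N$ with $f^*\cE=\bigoplus\cO(a_i)$, and let $j,m$ be positive integers with $m\leq2j$. Let $\Xi\subset H^0(f^*\cE(-j[0]))$ be a subspace of dimension $c$ such that
$$\theta\cdot\xi^2\neq0\quad\text{in }H^1\big(f^*\cE(-m[0])\big)\qquad\text{for all }0\neq\xi\in\Xi .$$
Then $G_N\geq(2j/m)^c\big/\prod_ia_i!$.
\end{prop}

\begin{proof}
Let $\mathcal H$ be the space of linear functions of $v_1,\dots,v_{m-1}$ which vanish on $T_fM_N$. For $h\in\mathcal H$, the restriction of $h$ to $M_N$ has a critical point at $f$. Let $q_h$ be its quadratic term. Explicitly, if
$$\tilde f+\epsilon\xi+\epsilon^2\eta+\cdots$$
is an arc in $M_N$, then $q_h(\xi)=h(\eta)$. For each $z$ this arc lies in $Y$, so $(\xi^2,2\eta)$ is a global section of $f^*\cW$.

Suppose that $\xi\in\Xi$ and $q_h(\xi)=0$ for all $h\in\mathcal H$. Then $\eta\equiv\eta'\bmod z^m$ for some $\eta'\in T_fM_N$. The section $(\xi^2,2\eta-2\eta')$ of $f^*\cW$ vanishes to order at least $m$ at $0$. So $\xi^2$ lifts to $f^*\cW(-m[0])$, which means that $\theta\cdot\xi^2=0$, and hence $\xi=0$. It follows that, for general $h_1,\dots,h_c\in\mathcal H$, the quadrics $q_{h_1},\dots,q_{h_c}$ have no common zero on $\Xi\setminus\{0\}$.

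Next, order the basis $\{y_{i,k}\}$ of Proposition \ref{prop:jets} by increasing $k$. By Gaussian elimination, the annihilator of $\Xi$ has a basis $g_1,\dots,g_{N-c}$ consisting of linear combinations of the $y_{i,k}$ with distinct highest terms. Every $y_{i,k}$ with $k<j$ annihilates $\Xi$. So the $c$ functions $y_{i,k}$ which do not occur as highest terms all have $k\geq j$. The product of the weights of $g_1,\dots,g_{N-c}$ is therefore at most $j^{-c}\prod a_i!$.

The level set of $(g_1,\dots,g_{N-c})$ through $f$ is a smooth germ with tangent space $\Xi$. On this germ, the functions $h_i-h_i(f)$ have leading terms $q_{h_i}|_\Xi$, so they cut out $f$ with multiplicity $2^c$. Each $h_i$ has weight at most $m$. Apply Lemma \ref{lem:volume} and Theorem \ref{thm:open_closed}.
\end{proof}

From now on we take $\alpha=\alpha_0$ and put $r=\rk S^2\cE$.

\begin{lemma}\label{lem:nonsplit}
Suppose that $\cE$ is semistable and $X\not\cong\PP^n$. Then
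$$P_\cW(r)<\frac{2r}{n+1}.$$
\end{lemma}

\begin{proof}
The bundles $\cE$ and $S^2\cE$ are semistable, of slopes $1/(n+1)$ and $2/(n+1)$. So a subsheaf $F\subset\cW$ of rank $i$ satisfies
$$c_1(F)\cdot\alpha_0\leq\frac{i+\min\{i,r\}}{n+1}.$$
The right-hand side is concave in $i$ and has a corner at $i=r$. The degrees of subsheaves form a discrete set. Hence, if the lemma fails, equality holds for some $F$ of rank $r$. Such an $F$ meets $\cE$ trivially and maps isomorphically onto $S^2\cE$ in codimension one. By Hartogs' theorem, \eqref{eqn:W} splits.

We show that this forces $X\cong\PP^n$; compare Ye's theorem on projective connections \cite{Ye}. A splitting is a lift $B:S^2\cE\to V\otimes L$ of $\II$. If $D$ is the flat connection of $V$, then $\nabla_\xi\xi'=D_\xi\xi'-B(\xi,\xi')$ is an invariant holomorphic connection on $T_Y$. Differentiating invariant vector fields along the Euler field defines an endomorphism $A$ of $\cE$. Its characteristic polynomial is constant, because $X$ is compact.

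Let $f:\PP^1\to X$ be any rational curve, of degree $N$, with $f^*\cE=\bigoplus\cO(a_i)$. Lift it to a map $\hat f:\C^2\setminus\{0\}\to Y$ which is homogeneous of degree $\ell N$. The bundle $\hat f^*T_Y$ has a frame in which the sections of $\cO(a_i)$ have coefficients homogeneous of degree $a_i$. The connection form $\Gamma$ of $\hat f^*\nabla$ in this frame extends across the origin. Differentiating along the Euler field $\mathbf e$ of $\C^2$, we get
$$\ell N\,\hat f^*A=\mathrm{diag}(a_0,\dots,a_n)+\Gamma(\mathbf e).$$
The last term vanishes at the origin. So the numbers $a_i/\ell N$ are the eigenvalues of $A$, and they do not depend on $f$.

By semistability and Proposition \ref{prop:GM}, there are curves for which all the $a_i/N$ are arbitrarily close to $1/(n+1)$. Hence $a_0=\dots=a_n$ for every rational curve. Every rational curve then has degree at least $n+1$, and $X\cong\PP^n$ by the theorem of Cho--Miyaoka--Shepherd-Barron \cite{CMS}.
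\end{proof}

\subsection{The case of equality}\label{sec:equality}
We have $\rho(\PP^n)=n+1$. In view of Proposition \ref{prop:tian} and Lemma \ref{lem:growth}, Theorem \ref{thm:main} follows from the next result.

\begin{thm}\label{thm:strict}
If $\cE$ is semistable with respect to $\alpha_0$ and $X\not\cong\PP^n$, then $\lambda(X)>n+1$.
\end{thm}

\begin{proof}
Put $\kappa=2r/(n+1)-P_\cW(r)$, which is positive by Lemma \ref{lem:nonsplit}. Put $b=r(n+1)$, and fix $\epsilon$ with
$$0<\epsilon<\min\Big\{\frac{\kappa}{2rb},\ \frac1{4(n+1)}\Big\}.$$
Let $N$ be large, and let $c=\lfloor\epsilon N\rfloor$. Choose $f\in\mathcal R_N$ passing through a very general point and satisfying Proposition \ref{prop:GM} for both $\cE$ and $\cW$. Then
$$f^*\cE=\bigoplus_i\cO(a_i),\qquad a_i=\frac{N}{n+1}+O(1).$$
Here and below, $O(1)$ is bounded independently of $N$. Put $a=\min a_i$. We will construct a subspace $\Xi$ as in Proposition \ref{prop:gain}.

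\emph{Step 1: a component of $\theta$ of large rank.}
Choose a nonzero section $e_i$ of each summand $\cO(a_i-a)$ of $f^*\cE(-a)$. Let $e$ run over the $r$ sections $e_i$ and $e_i+e_{i'}$ with $i<i'$. The classes $\theta\cdot e^2\in H^1(f^*\cE(-2a))$ have $b$ components in all,
$$w_{e,s}\in H^1\big(\cO(a_s-2a)\big),\qquad 0\leq s\leq n .$$
We claim that one of them is annihilated by no nonzero section of $\cO(2c-2)$.

Otherwise, the product of $b$ such sections annihilates every $\theta\cdot e^2$, and hence every $\theta\cdot e_ie_{i'}$ with $i\leq i'$. Multiplying the $e_ie_{i'}$ by this product gives a subsheaf $\cO(2a-b(2c-2))^{r}\subset f^*S^2\cE$ which lifts to $f^*\cW$. Proposition \ref{prop:GM} gives
$$r(2a-2bc)\leq N\Big(\frac{2r}{n+1}-\kappa\Big)+O(1).$$
So $\kappa N\leq2rbc+O(1)$, which contradicts the choice of $\epsilon$.

Fix $w=w_{e,s}$ as in the claim. By Serre duality, $w$ is a linear form on the polynomials of degree at most $k=2a-a_s-2$. Our choice of $\epsilon$ ensures that $k>4c-4$ for large $N$.

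\emph{Step 2: the choice of base point.}
For a polynomial $g$ of degree at most $2c-2$, set
$$F_g(\zeta)=w\big(g(z)\,(z-\zeta)^{k-2c+2}\big).$$
The powers $(z-\zeta)^{k-2c+2}$ span the polynomials of degree at most $k-2c+2$. So Step 1 shows that $g\mapsto F_g$ is injective. Its image is a space of polynomials in $\zeta$ of dimension $2c-1$, and the Wronskian of this space is not identically zero.

Choose $\zeta$ such that the Wronskian does not vanish at $\zeta$ and $f(\zeta)$ is very general. Translate the coordinate so that $\zeta=0$, and take $p=f(0)$. No nonzero $F_g$ vanishes to order $2c-1$ at $0$. In other words, for each $g\neq0$ of degree at most $2c-2$ there is a polynomial $\phi$ of degree at most $2c-2$ such that
\begin{equation}\label{eqn:hankel}
w\big(z^{k-4c+4}\,g\,\phi\big)\neq0 .
\end{equation}

\emph{Step 3: conclusion.}
Put $j=a-c+1$ and $m=a_s+2c$, so that $2j-m=k-4c+4>0$. Let
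$$\Xi=\{z^ju(z)\,e:\ \deg u\leq c-1\}\subset H^0\big(f^*\cE(-j[0])\big).$$
For $\xi=z^jue$, the $s$-th component of $\theta\cdot\xi^2$ lies in $H^1(\cO(a_s-m))$. It is the linear form $\phi\mapsto w(z^{2j-m}u^2\phi)$ on the polynomials of degree at most $m-a_s-2=2c-2$. By \eqref{eqn:hankel} with $g=u^2$, it is nonzero whenever $u\neq0$. Proposition \ref{prop:gain} now gives
$$N!\,G_N\geq\Big(\frac{2j}{m}\Big)^c\frac{N!}{a_0!\cdots a_n!}.$$
Taking $N$-th roots and letting $N\to\infty$, we obtain
$$\lambda(X)\geq(n+1)\left(\frac{2-2(n+1)\epsilon}{1+2(n+1)\epsilon}\right)^{\epsilon}.$$
The fraction is greater than $1$, because $(n+1)\epsilon<1/4$.
\end{proof}

\begin{remark}
K-semistability was used only through the semistability of $\cE$. Thus \eqref{eqn:galkin} holds for every Fano manifold whose canonical extension is slope semistable with respect to $-K_X$.
\end{remark}

\appendix

\section{Slopes of the canonical extension}\label{app:tian}
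We prove Proposition \ref{prop:tian}, following \cite{Tia}. Let $0<t<R(X)$, and choose a K\"ahler form $\omega\in2\pi c_1$ with $\Ric(\omega)\geq t\omega$. Regard $\omega$ as a $(0,1)$-form $\gamma$ with values in $\mathcal Hom(T_X,\cO_X)$, normalized so that it has the identity matrix in a unitary frame. For $s>0$, the operator
$$\begin{pmatrix}\bar\partial&\sqrt s\,\gamma\\0&\bar\partial\end{pmatrix}$$
on $\cO_X\oplus T_X$ defines a holomorphic bundle isomorphic to $\cE$. Give it the orthogonal sum metric.

Since $\gamma$ is parallel, the Gauss--Codazzi equations show that the mean curvature is block diagonal. It equals $ns$ on $\cO_X$, and $\Ric-s\,\mathrm{Id}$ on $T_X$. For $s=t/(n+1)$, it is therefore at least $nt/(n+1)$ on both summands.

Let $Q$ be a torsion-free quotient of $\cE$. The Chern--Weil formula for saturated subsheaves \cite[Chapter V]{Kob} gives
$$2\pi n\,c_1(Q)\cdot[\omega]^{n-1}\ \geq\ \rk(Q)\,\frac{nt}{n+1}\int_X\omega^n .$$
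Equivalently, $c_1(Q)\cdot\alpha_0\geq\rk(Q)\,t/(n+1)$. Hence $\mu_n\geq t/(n+1)$, and we let $t$ tend to $R(X)$.

If $X$ is K-semistable, then $R(X)=1$. The $n+1$ slopes are then at least $1/(n+1)$ and have sum $1$, so they are all equal. \qed

\begin{thebibliography}{99}

\bibitem{BLRT} R.~Beheshti, B.~Lehmann, E.~Riedl, and S.~Tanimoto, \emph{Moduli spaces of rational curves on Fano threefolds}, Adv. Math. \textbf{408} (2022).

\bibitem{BBJ} R.~Berman, S.~Boucksom, and M.~Jonsson, \emph{A variational approach to the Yau--Tian--Donaldson conjecture}, J. Amer. Math. Soc. \textbf{34} (2021).

\bibitem{BCHM} C.~Birkar, P.~Cascini, C.~Hacon, and J.~McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010).

\bibitem{BDPP} S.~Boucksom, J.-P. Demailly, M.~P\u{a}un, and T.~Peternell, \emph{The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}, J. Algebraic Geom. \textbf{22} (2013).

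\bibitem{Bra} A.~Braverman, \emph{Instanton counting via affine Lie algebras I: equivariant $J$-functions of (affine) flag manifolds and Whittaker vectors}, CRM Proc. Lecture Notes \textbf{38}, Amer. Math. Soc., 2004.

\bibitem{Bri} M.~Brion, \emph{Equivariant Chow groups for torus actions}, Transform. Groups \textbf{2} (1997).

\bibitem{CCLT} K.~Chan, C.-H. Cho, S.-C. Lau, and H.-H. Tseng, \emph{Gross fibrations, SYZ mirror symmetry, and open Gromov--Witten invariants for toric Calabi--Yau orbifolds}, J. Differential Geom. \textbf{103} (2016); arXiv:1306.0437.

\bibitem{CRZ} I.~Cheltsov, Y.~Rubinstein, and K.~Zhang, \emph{Basis log canonical thresholds, local intersection estimates, and asymptotically log del Pezzo surfaces}, Selecta Math. (N.S.) \textbf{25} (2019).

\bibitem{CH} D.~Cheong and M.~Han, \emph{Galkin's lower bound conjecture for Lagrangian and orthogonal Grassmannians}, Bull. Korean Math. Soc. \textbf{57} (2020).

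\bibitem{CMS} K.~Cho, Y.~Miyaoka, and N.~Shepherd-Barron, \emph{Characterizations of projective space and applications to complex symplectic manifolds}, Adv. Stud. Pure Math. \textbf{35}, Math. Soc. Japan, 2002.

\bibitem{ESSSW} L.~Evans, L.~Schneider, R.~Shifler, L.~Short, and S.~Warman, \emph{Galkin's lower bound conjecture holds for the Grassmannian}, Comm. Algebra \textbf{48} (2020).

\bibitem{Fle} H.~Flenner, \emph{Restrictions of semistable bundles on projective varieties}, Comment. Math. Helv. \textbf{59} (1984).

\bibitem{Fuj} K.~Fujita, \emph{Optimal bounds for the volumes of K\"ahler--Einstein Fano manifolds}, Amer. J. Math. \textbf{140} (2018).

\bibitem{Gal} S.~Galkin, \emph{The conifold point}, preprint, arXiv:1404.7388.

\bibitem{GGI} S.~Galkin, V.~Golyshev, and H.~Iritani, \emph{Gamma classes and quantum cohomology of Fano manifolds: Gamma conjectures}, Duke Math. J. \textbf{165} (2016).

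\bibitem{GHIKLS} S.~Galkin, J.~Hu, H.~Iritani, H.-Z. Ke, C.~Li, and Z.~Su, \emph{Revisiting Gamma conjecture I: counterexamples and modifications}, preprint, 2024.

\bibitem{Giv} A.~Givental, \emph{Equivariant Gromov--Witten invariants}, Internat. Math. Res. Notices (1996), no.~13.

\bibitem{GP} T.~Graber and R.~Pandharipande, \emph{Localization of virtual classes}, Invent. Math. \textbf{135} (1999).

\bibitem{Har} R.~Hartshorne, \emph{Ample vector bundles on curves}, Nagoya Math. J. \textbf{43} (1971).

\bibitem{HKLS} J.~Hu, H.-Z. Ke, C.~Li, and Z.~Su, \emph{On Galkin's lower bound conjecture}, preprint, 2024.

\bibitem{HKLY} J.~Hu, H.-Z. Ke, C.~Li, and T.~Yang, \emph{Gamma conjecture I for del Pezzo surfaces}, Adv. Math. \textbf{386} (2021).

\bibitem{HK} Y.~Hu and S.~Keel, \emph{Mori dream spaces and GIT}, Michigan Math. J. \textbf{48} (2000).

\bibitem{Joh} S.~Johnston, \emph{Quantum periods, toric degenerations and intrinsic mirror symmetry}, preprint, arXiv:2501.01408.

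\bibitem{JLR} E.~Jovanovic, B.~Lehmann, and E.~Riedl, \emph{Free curves and fundamental groups}, preprint, 2025.

\bibitem{Ke} H.-Z. Ke, \emph{On Conjecture $\mathcal O$ for projective complete intersections}, Int. Math. Res. Not. IMRN (2024).

\bibitem{Kob} S.~Kobayashi, \emph{Differential geometry of complex vector bundles}, Princeton University Press, 1987.

\bibitem{Kol96} J.~Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem{Kol00} J.~Koll\'ar, \emph{Fundamental groups of rationally connected varieties}, Michigan Math. J. \textbf{48} (2000).

\bibitem{LR} B.~Lehmann and E.~Riedl, \emph{Restricted tangent bundles for general free rational curves}, Int. Math. Res. Not. IMRN (2023).

\bibitem{Li17} C.~Li, \emph{Yau--Tian--Donaldson correspondence for K-semistable Fano manifolds}, J. Reine Angew. Math. \textbf{733} (2017).

\bibitem{Li21} C.~Li, \emph{On the stability of extensions of tangent sheaves on K\"ahler--Einstein Fano/Calabi--Yau pairs}, Math. Ann. \textbf{381} (2021).

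\bibitem{LLY} B.~Lian, K.~Liu, and S.-T. Yau, \emph{Mirror principle I}, Asian J. Math. \textbf{1} (1997).

\bibitem{Man} T.~Mandel, \emph{Fano mirror periods from the Frobenius structure conjecture}, preprint, 2019.

\bibitem{Mor} S.~Mori, \emph{Projective manifolds with ample tangent bundles}, Ann. of Math. (2) \textbf{110} (1979).

\bibitem{Ou} W.~Ou, \emph{On generic nefness of tangent sheaves}, Math. Z. \textbf{304} (2023).

\bibitem{PRT} A.~Patel, E.~Riedl, and D.~Tseng, \emph{Moduli of linear slices of high degree smooth hypersurfaces}, Algebra Number Theory \textbf{18} (2024).

\bibitem{Tia} G.~Tian, \emph{On stability of the tangent bundles of Fano varieties}, Internat. J. Math. \textbf{3} (1992).

\bibitem{Ton} D.~Tonkonog, \emph{String topology with gravitational descendants, and periods of Landau--Ginzburg potentials}, preprint, 2018.

\bibitem{Ye} Y.-G. Ye, \emph{On Fano manifolds with normal projective connections}, Internat. J. Math. \textbf{5} (1994).

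\end{thebibliography}

\end{document}
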